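# The sharp relaxation time of the low-temperature Ising model on $\mathbb Z^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We start the Metropolis dynamics of the Ising model on $\mathbb Z^2$ from the all-minus state, with a fixed small positive field, and let $\beta\to\infty$. The time at which the plus phase takes over was known up to a factor $e^{o(\beta)}$. We determine it up to a factor $1+o(1)$. The transition is abrupt, the prefactor is an explicit multiple of $\beta^{-1/3}$, and the Kolmogorov–Avrami law fails.

## 1. Introduction

Fix $h\in(0,1)$ with $2/h\notin\mathbb N$. Let $(\sigma_t)$ be the process on $\{-1,+1\}^{\mathbb Z^2}$, started from all minus, in which the spin at $z$ flips at rate
$$\exp\Big(-\beta\Big[\sigma(z)\Big(h+\sum_{z'\sim z}\sigma(z')\Big)\Big]^+\Big).$$
Put $\ell_c=\lceil 2/h\rceil$ and $\Gamma=4\ell_c-h(\ell_c(\ell_c-1)+1)$.

**Previous results.** On a fixed torus, Neves and Schonmann [NS] showed that the transition takes time $e^{\beta\Gamma+o(\beta)}$, and Bovier and Manzo [BM] found the prefactor. Bovier, den Hollander and Spitoni [BHS] found the prefactor for the first nucleation in a growing torus. They point out that the arrival of the plus phase at a given site is a different problem.

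For that problem, the best result I know is due to Dehghanpour and Schonmann [DS1]: on $\mathbb Z^2$ the relaxation time is $\exp(\beta(\Gamma+2-h)/3+o(\beta))$. Cerf and Manzo [CM] obtained the same precision in all dimensions. For a simplified irreversible model [DS2], Bollobás, Griffiths, Morris, Rolla and Smith [BGMRS] showed that coalescence of droplets produces a logarithmic correction. In the regime corresponding to the Ising model, they found the relaxation time up to a constant factor.

**New results.** For $z>0$, let $g(z)$ be the unique positive solution of
$$g\int_0^1e^{-gu+zu^2/2}\,du=1,\qquad\text{and put}\qquad\lambda=\int_0^\infty g(z)\,dz\in(0,\infty).\tag{1}$$

**Theorem 1.** *Let*
$$t_*=\left(\frac{9\lambda}{32(2\ell_c-1)(2-h)}\right)^{1/3}\beta^{-1/3}\,e^{\beta(\Gamma+2-h)/3}.$$
*For every $\gamma\in(0,1)$, as $\beta\to\infty$,*
$$\sup_{t\le(1-\gamma)t_*}P(\sigma_t(0)=+1)\to0,\qquad\inf_{t\ge(1+\gamma)t_*}P(\sigma_t(0)=+1)\to1.$$

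In the irreversible model, a site with $0$, $1$ or at least $2$ infected neighbours is infected at rate $I$, $\varepsilon$ or $1$ respectively. For polynomially related rates, we obtain the constant left undetermined in [BGMRS, Theorem 1.1(c)].

**Theorem 2.** *Fix $\kappa>0$ and let $I\to0$ with $I^{1/2-\kappa}\le\varepsilon\le I^\kappa$. The infection time of the origin, divided by $\big(\lambda/(4I\varepsilon\log(1/\varepsilon))\big)^{1/3}$, tends to $1$ in probability.*

**Method.** Foo, Leder and Schweinsberg [FLS] study successive mutations in space by giving each level its own Poisson process. A point of level $k$ counts only inside the space-time cone of a counted point of level $k-1$, and disjoint cones are independent.

We use this construction at two scales. On the face of a droplet, the levels are successive rows, and nested cones give the exact growth speed. In the plane, the cones of the nuclei form a Poisson family of squares. We determine when these squares coalesce by adapting the methods of Aizenman and Lebowitz [AL] and Holroyd [H]. We also use space-time clusters [DS1], backward paths [KS], and domination by merging rectangles [BGMRS].

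## 2. Preliminaries

Until Section 8, set
$$\varepsilon=e^{-\beta(2-h)},\qquad I=\tfrac43(2\ell_c-1)e^{-\beta\Gamma},\qquad v=\sqrt{4\varepsilon/3}.$$
Then $t_*$ is characterised by
$$p_*:=4Iv^2t_*^3=\frac{2\lambda}{\log(1/\varepsilon)}.\tag{2}$$
Since $\Gamma>2\ell_c-h\ge6-h$, both $t_*e^{-2\beta}$ and $\varepsilon t_*$ grow exponentially in $\beta$. Put
$$T=\lceil\beta^2/v\rceil,\qquad M=vT\sim\beta^2,\qquad L=\lceil\beta^5\rceil.$$
Throughout, $\delta>0$ is a small constant, distances are in the sup norm, and rectangles are closed and axis-parallel.

"Whp" means with probability tending to $1$, simultaneously at all positions in $[-100t_*,100t_*]^2\times[0,3t_*]$. This region has $e^{O(\beta)}$ integer points, so a local failure probability $e^{-\Omega(\beta^2)}$ is always affordable.

### Marks

Each site carries independent Poisson processes of marks.

- A $U_j$-mark ($j=0,1,2$) makes the site plus if it has at least $j$ plus neighbours. The rates are $e^{-\beta(4-h)}$, $\varepsilon-e^{-\beta(4-h)}$ and $1-\varepsilon$.
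- A $D_j$-mark ($j=1,\dots,4$) makes it minus if it has at most $j$ plus neighbours. The rates are $1-e^{-\beta h}$, $e^{-\beta h}-e^{-\beta(2+h)}$, $e^{-\beta(2+h)}-e^{-\beta(4+h)}$ and $e^{-\beta(4+h)}$.

This constructs the dynamics, monotonically in the initial and boundary conditions. In particular, $P(\sigma_t(0)=+1)$ is nondecreasing in $t$. We call the marks $D_2,D_3,D_4$ *noise*.

A *run* is a sequence of $U_2$-marks at increasing times, at consecutive sites in one coordinate direction. Poisson tail bounds give a constant $K_0$ such that whp:

- **(G1)** Every site has a $U_2$-mark in every time interval of length $\beta^2$.
- **(G2)** Every space-time box with sides at most $\beta^6$ contains at most $K_0$ noise marks.
- **(G3)** In any time interval of length $u\le2T$, the longest run from a given site in a given direction has length between $(1-\delta/2)u-\beta^2$ and $(1+\delta)u+\beta^2$.

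Partition the space-time of each row into *cells* of $L$ sites by $L$ time units. The *race* of a $U_1$-mark at $(z,s)$ is decided by the first later mark among the $D_1$-marks at $z$ and the $U_2$-marks at $z\pm e_1$. It is *won* if that mark is a $U_2$-mark, which has probability $2/3+o(1)$. It is *internal* if $z\pm e_1$ and the deciding mark belong to the cell of $(z,s)$.

### Cited results

Write $\boxminus,\boxplus$ for the constant configurations and $\tau$ for hitting times.

**(T1)** [BM; see also BH, Chapter 17] On a fixed, sufficiently large $n\times n$ torus, $E_\boxminus\tau_\boxplus=(1+o(1))/(n^2I)$.

**(T2)** [MNOS] Consider a Metropolis chain on a fixed finite space. The stability level of a state is the least rise in energy needed to reach a state of lower energy. If $a>V$, then from any state the chain hits the set of states of stability level greater than $V$ by time $e^{\beta a}$, except with probability $o(e^{-A\beta})$ for every $A$.

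**(T3)** [LS, VK, T] For a homogeneous Poisson process in a square with $m$ expected points, and fixed $\eta>0$, the longest increasing chain has length between $(2-\eta)\sqrt m$ and $(2+\eta)\sqrt m$, except with probability $e^{-\Omega(\sqrt m)}$.

**(T4)** Increasing events of a marked Poisson process in a bounded region are positively correlated (Harris's inequality). The probability that they occur on disjoint sets of points is at most the product of their probabilities (the BK inequality [B]).

### Nested cones

Fix $c\in[1/2,2]$. Let $\Pi_y$, $y\in\mathbb Z$, be independent Poisson processes on $\mathbb R^2$ of intensity $cv^2/2$. A *$w$-chain* is a sequence $(x_j,s_j)\in\Pi_{y+j}$, $1\le j\le m$, such that
$$s_{j+1}\ge s_j+w+|x_{j+1}-x_j|/c.\tag{3}$$

**Lemma 3.** *Fix $\eta\in(0,c)$, and let $w=w(\beta)$ satisfy $|w|\le\beta^{10}$. Whp:*

*(a) Every $w$-chain with $m\le2M$ points and $s_m-s_1\le u$, where $0\le u\le2T$, has $m\le cvu+\eta M$.*

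*(b) For all integers $x,y,s$, there is a $w$-chain of $\lfloor(c-\eta)M\rfloor$ points, beginning in $\Pi_{y+1}$, such that (3) still holds when $(x,s)$ is prepended and $(x,s+T)$ is appended.*

*Proof.* For fixed $y$, shift the times of $\Pi_{y+j}$ by $-jw$. This preserves the law and changes durations by $o(T)$, so we may take $w=0$. Chains between two points at time distance $u$ lie in a parallelogram of area at most $cu^2/2$, with equality if the two points have the same position. A linear map turns it into a square and turns (3) into the product order.

Let $A_0$ be this square. Let $A_j$ be the part of it strictly above some point of $\Pi_{y+j}\cap A_{j-1}$. The longest chain has length $\max\{j:A_j\ne\emptyset\}$.

Now run the same construction with a single process $\Pi$ at all levels. Then $A_1,\dots,A_j$ are determined by the points outside $A_j$, so given these sets, $\Pi\cap A_j$ is still Poisson. The two sequences $(A_j)$ therefore have the same law.

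Apply (T3), noting that $2\sqrt{(cv^2/2)(cu^2/2)}=cvu$. For (a), first enlarge the parallelogram to have integer tips and duration at least $\eta T/10$. A union bound finishes the proof. ∎

## 3. Merging Poisson squares

**Lemma 4.** *The function $g$ is well defined, smooth, strictly decreasing, integrable and convex.*

*Proof.* The equation in (1) is equivalent to
$$g\int_0^1e^{g(1-u)}(e^{zu^2/2}-1)\,du=1.$$
The left side has positive derivatives in $g$ and $z$, and increases from $0$ to $\infty$ with $g$. This gives the first three claims. Restricting the integral to $[1/2,1]$ and to $[1/4,1/2]$ gives $g\le2/(e^{z/8}-1)$ and $ge^{g/2}\le128/z$. So $g$ is integrable.

Let $U$ have density $ge^{-gu+zu^2/2}$ on $[0,1]$. Put $y=-g'>0$ and $\phi(u)=yu+u^2/2$. Differentiating $\int_0^1e^{-gu+zu^2/2}du=1/g$ twice in $z$ gives
$$E\phi(U)=y/g,\qquad y'\,(1/g-EU)=E\phi(U)^2-2(E\phi(U))^2.$$
The first identity gives $1/g-EU>0$. So it suffices to show that $E\phi(U)^2\le2(E\phi(U))^2$.

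Let $F(u)=P(U>u)$ and $H=-F'/F$. Then $H(0)=g$ and $H'=H(H-g+zu)$. Hence $H\ge g$, $H$ increases, and $H'$ increases. Define
$$\Psi(u)=\int_u^1\phi'F-\frac ygF(u).$$
We have $\Psi(0)=\Psi(1)=0$ and $\Psi'=F\cdot(yH/g-y-u)$. The last factor is convex and vanishes at $0$, so once positive it stays positive. Thus $\Psi\le0$, and
$$\tfrac12E\phi(U)^2-(E\phi(U))^2=\int_0^1\phi'\Psi\le0.\qquad∎$$

**Lemma 5.** *Place intervals on $\mathbb R$ with Poisson intensity $z$ and independent uniform lengths in $[0,1]$. Then $[0,a]$ is covered with probability at least $C^{-1}e^{-g(z)a}$. A union of $m$ disjoint intervals of total length $a$ is covered with probability at most $C^me^{-g(z)a}$. The constant $C$ is uniform for $z$ in compact subsets of $(0,\infty)$.*

*Proof.* Let $X_s\ge0$ be the largest overshoot beyond $s$ of an interval starting at or before $s$. Almost surely, $[0,a]$ is covered exactly when $X>0$ on $[0,a]$; call this event $E_a$. Until it hits $0$, the Markov process $X$ has generator
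$$\mathcal Lf(x)=-f'(x)+z\int_x^1(f(r)-f(x))\,dr.$$
Take $f(x)=\int_{1-x}^1e^{-gu+zu^2/2}du$. The function $\mathcal Lf+gf$ has derivative zero, and it vanishes at $1$ by (1). As $f(0)=0$, we obtain
$$E[f(X_a);E_a]=e^{-ga}Ef(X_0).$$
This gives the lower bound. Also $P(E_{a+1})\le E[zX_a;E_a]\le Ce^{-ga}$, since a new interval must start within distance $X_a$ of $a$, and $x\le Cf(x)$. For several intervals, shorten each by $1$ to make the covering events independent. ∎

To *merge* two intersecting rectangles is to replace them by the smallest rectangle containing both. A rectangle is *spanned* by a finite family of squares if it arises from a subfamily by successive merges.

Merging until no merge is possible gives the *closure* of the family. It is the smallest finite union of disjoint rectangles that contains the family, so it is monotone in the family. A merge at most doubles the longest side. Hence a spanned rectangle with long side at least $b$ contains one with long side in $[b,2b]$, provided that $b$ exceeds the sides of the squares [AL].

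Let $\mathcal P_p$ be a Poisson family of squares whose centres have intensity $p$ and whose sides are uniform in $[0,1]$. Put $N=\lceil p^{-3}\rceil$.

**Proposition 6.** *Let $\mathcal C$ be the closure of the squares of $\mathcal P_p$ centred in $[-2N,2N]^2$. As $p\to0$:*

*(a) $P(\mathcal C\supset[0,N]^2)\ge e^{-(2\lambda+o(1))/p}$;*

*(b) $P(\mathcal C\text{ has a rectangle with long side at least }p^{-2})\le e^{-(2\lambda-o(1))/p}$;*

*(c) $P(0\in\mathcal C)\to0$.*

*Proof.* (a) Suppose that $\mathcal C\supset[0,a]^2$. Then $\mathcal C\supset[0,a']^2$ if the horizontal projections of the squares with centre ordinate in $[0,a]$ cover $[a,a']$, and the same holds with the axes exchanged. For $a'=a+1/4$, a single square achieves the first covering with probability $1-e^{-9pa/32}$. Write this probability as $e^{-\psi(pa)}$. The function $\psi$ is decreasing and integrable.

Fix a small $\eta$ with $1/\eta\in\mathbb N$. Begin with one square containing $[0,1/4]^2$, which has probability $\Omega(p)$. Use steps of size $1/4$ up to $\eta/p$, steps of size $\eta/p$ up to $1/(\eta p)$, and steps of size $1/4$ up to $N$. By Harris's inequality and Lemma 5,
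$$-p\log P(\mathcal C\supset[0,N]^2)\le2\eta\sum_{j\ge1}g(j\eta)+8\int_0^\eta\psi+8\int_{1/(2\eta)}^\infty\psi+o(1).$$
The first term is at most $2\lambda$. Let $\eta\to0$.

(c) If a spanned rectangle with long side in $(j-1,j]$ contains $0$, then at least $j$ squares are centred in $[-j,j]^2$. This has probability at most $(4epj)^j$, and the sum over $j\le1/(100p)$ tends to $0$. Any larger spanned rectangle contains one with long side between $1/(400p)$ and $1/(200p)$. By the same count, such a rectangle exists with probability at most $p^{-O(1)}e^{-\Omega(1/p)}$.

(b) Fix $\eta>0$ and a large $B$. Put $\tilde g(z)=g(z+3\eta)$ and
$$W(a,b)=2\int_0^{a\wedge b}\tilde g+|a-b|\,\tilde g(a\wedge b).$$
Convexity gives $\partial_aW\le\tilde g(b)$ and $\partial_bW\le\tilde g(a)$. So the increment of $W$ along an increasing path is at most its *cost* $\int\tilde g(y)\,dx+\tilde g(x)\,dy$. Equality holds for a path from $0$ that follows the diagonal and then moves parallel to an axis.

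For an $a\times b$ rectangle $R$, put $\varphi(R)=a+b$ and $W_p(R)=W(pa,pb)/p$. If $R'$ is the merge of $R_1$ and $R_2$, then
$$W_p(R')\le W_p(R_1)+W_p(R_2).\tag{4}$$
Indeed, let $\mathbf a',\mathbf a_1,\mathbf a_2$ be their dimensions multiplied by $p$. Let $\pi$ be an increasing path from $0$ to $\mathbf a_2$ of cost $W(\mathbf a_2)$. The path $(\mathbf a_1+\pi)\wedge\mathbf a'$ joins $\mathbf a_1$ to $\mathbf a'$. Its coordinates are at least those of $\pi$ and its increments are at most those of $\pi$, so it costs no more.

Round every spanned rectangle outwards to integer corners. Rounding commutes with merging. Let $S(R)$ be the event that $R$ is the rounding of a spanned rectangle. We claim that
$$P(S(R))\le p^{-C}e^{-W_p(R)}\qquad\text{whenever }\varphi(R)\le5B/p.\tag{5}$$
Constants here may depend on $\eta$ and $B$.

Suppose first that $\varphi(R)\le Z/p$ and that $R$ has long side $b\ge3$. Then $S(R)$ requires $b-2$ squares in $R$, which has probability at most $(3eZ)^{b-2}$. Since $W_p(R)\le2\tilde g(0)b$, (5) holds in this range if $Z$ is a small constant. The case $b\le2$ is trivial.

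We now increase the bound on $\varphi$ in steps of $\theta/p$, where $\theta\le\min(\eta,Z/2)$ is a small constant. There are boundedly many steps, so $C$ may grow at each one. In a merge tree for $R$, choose a deepest rectangle $R'$ with $\varphi(R')>\varphi(R)-\theta/p$. It is the merge of two rectangles $R_1,R_2$ to which the induction hypothesis applies.

Let $R$ be $a\times b$ and $R'$ be $(a-s)\times(b-t)$. Obtain $J_x$ from the horizontal projection of $R$ by removing that of $R'$ and a unit interval at each end. Define $J_y$ similarly. Let $E$ be the event that the projections of the squares centred in $R$ cover $J_x$ and $J_y$. Then $S(R_1)$, $S(R_2)$ and $E$ occur disjointly.

Condition on the squares that meet both $J_x\times\mathbb R$ and $\mathbb R\times J_y$. Their number $Y$ is Poisson with mean at most $p(s+2)(t+2)\le\theta(s+t)+C$. They leave uncovered at most $Y+2$ intervals of $J_x$, of total length at least $s-2-Y$, and similarly for $J_y$. The remaining squares in the two strips are independent. Their projections are dominated by the model of Lemma 5 with intensities $pb+\eta$ and $pa+\eta$. Hence
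$$P(E)\le E[C^{Y+1}]\,e^{-sg(pb+\eta)-tg(pa+\eta)}\le C'e^{-sg(pb+2\eta)-tg(pa+2\eta)}\le C'e^{W_p(R')-W_p(R)}.$$
The second inequality holds for small $\theta$, because $g$ is strictly decreasing and this $C$ does not depend on $\theta$. The third follows from the derivative bounds on $W$ and $\theta\le\eta$. The BK inequality, (4), and a union bound over the $O(p^{-8})$ pairs $R_1,R_2$ complete the induction.

The event in (b) implies $S(R)$ for one of $p^{-O(1)}$ rectangles with long side at least $B/p$ and $\varphi(R)\le5B/p$. For any $A<B$, such rectangles satisfy
$$pW_p(R)\ge\min\Big\{2\int_0^A\tilde g,\ (B-A)\tilde g(A)\Big\}.$$
Let $B\to\infty$, then $A\to\infty$, then $\eta\to0$. ∎

## 4. Nucleation in a fixed box

Choose constants with $h(\ell_c-2)<a_0<2-h<a_1<h(\ell_c-1)$. Set $T_0=e^{\beta a_0}$, $T_1=e^{\beta a_1}$ and $T_2=e^{2\beta}$, so that $T_0\ll T_1\ll T_2$.

Connect plus space-time points through neighbouring sites at equal times, and through time intervals during which a site stays plus. The *cluster* of a plus site at time $s$ is its component in the history up to time $s$. It is *large* if its spatial diameter exceeds $2K$ or its duration is at least $3T_0$, and *small* otherwise. Here $K$ is the constant in the next lemma.

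**Lemma 7.** *There is $K=K(h)$ with the following property. Fix $\delta>0$ and then a sufficiently large $n$. Run the dynamics from $\boxminus$ in an $n\times n$ box with minus boundary conditions. For large $\beta$:*

*(a) it reaches $\boxplus$ by time $T_2$ with probability at least $(1-\delta)n^2IT_2$;*

*(b) it has a large cluster by time $T_2$ with probability at most $(1+\delta)n^2IT_2$.*

*Proof.* Use the same marks for the box and for the $n\times n$ torus. The torus process dominates the box process. Let $\mathcal S$ be the set of configurations that contain a plus $\ell_c\times\ell_c$ square or, on the torus, a plus band of width $2$ winding around it.

*Step 1: recurrence.* The energy of a plus set is its perimeter minus $h$ times its area. At a local minimum, the plus components are rectangles or bands.

A side of length $m<\ell_c$ can be removed with barrier $h(m-1)$ and net energy change at most $hm-2<0$. A band of width $1$ has stability level at most $h$. A row can be added along a side of length at least $\ell_c$, with barrier at most $2-h$ and negative net change.

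By (T2), except with superexponentially small probability, either process hits $\{\boxminus\}\cup\mathcal S$ within time $T_0$ and hits $\{\boxminus,\boxplus\}$ within time $T_1$.

*Step 2: from $\mathcal S$, either process hits $\boxplus$ within time $T_1$ with probability $1-o(1)$.* By Step 1, it suffices to exclude a visit to $\boxminus$. A band of width $2$ persists until a $D_3$- or $D_4$-mark occurs, and this is unlikely within time $T_1$.

For a square, compare with the dynamics inside that square with minus boundary conditions. Just before some row or column first becomes empty, the perimeter is at least $4\ell_c$ and at least $\ell_c-1$ sites are minus. The energy has therefore risen by at least $h(\ell_c-1)$. By reversibility, this happens within time $T_1$ with probability $O(T_1e^{-\beta h(\ell_c-1)})=o(1)$.

*Step 3: the rate.* On the torus let $q(u)=P_\boxminus(\tau_\boxplus\le u)$, and take $u\sim T_2$. Monotonicity gives $E\tau_\boxplus\le u/q(u)$.

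Conversely, make repeated trials, each consisting of running for time $u-T_1$ and then waiting for $\{\boxminus,\boxplus\}$. A trial visits $\boxplus$ with probability $q'\le q(u)+o(e^{-\beta\Gamma})$, and $E\tau_\boxplus\ge(u-T_1)(1/q'-1)$. So (T1) gives $q(u)\sim n^2IT_2$. By Step 2, also
$$P_\boxminus(\tau_{\mathcal S}\le u)\sim n^2IT_2.\tag{6}$$

*Step 4: localisation.* Let $E$ be the event that every subinterval of $[0,T_2]$ of length $2T_0$ contains a visit of the torus process to $\{\boxminus\}\cup\mathcal S$, and contains at most $K$ marks of types $U_0,U_1$. Since $\varepsilon T_0$ is exponentially small, we can choose $K$, independently of $n$, so that $P(E^c)=o(e^{-\beta\Gamma})$.

On $E$, consider an excursion from $\boxminus$, stopped at $\tau_{\mathcal S}\wedge T_2$. It lasts at most $2T_0$. The set of sites that have been plus during it grows one site at a time. Its perimeter increases only at $U_0$- and $U_1$-marks, by at most $4$ each time. So it meets at most $2K$ rows and $2K$ columns. Thus there is no large cluster before $\tau_{\mathcal S}\wedge T_2$, and (6) gives (b).

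Finally, condition on $E\cap\{\tau_{\mathcal S}\le T_2-T_1\}$. By translation invariance, the last excursion avoids the boundary rows and columns of the box with probability at least $1-8K/n$. In that case the box process follows the same excursion and hits $\mathcal S$. Now (6) and Step 2 give (a). ∎

## 5. Droplets grow at speed at least $v$

Assume (G1)–(G3), and put $Q=2K_0+2$ and $c=1-\delta$. The *tile* at $z$ is the $Q\times Q$ square of sites with top right corner $z$. Let $O_s$ be the set of $z$ whose tile has been all plus at some time up to $s$. We say that $O_s$ contains a real rectangle if it contains the lattice points of its outward rounding.

Any plus set in which every site has two plus neighbours stays plus until it is hit by noise. This gives four deterministic facts.

**Healing.** *If $z\in O_s$ and its tile has no noise during $[s,s+\beta^3]$, then the tile is all plus at time $s+\beta^3$.*

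Suppose that the tile is all plus at time $s_0$. By (G2), two adjacent rows and two adjacent columns of it have no noise during $[s_0,s_0+\beta^5]$, so they stay plus. By (G1), this cross fills the tile in any noise-free subinterval of length $\beta^3$. Every interval of length $\beta^4$ contains such a subinterval. By induction, the all-plus times have gaps at most $\beta^4$. We may therefore take $s_0\in[s-\beta^4,s]$, and the claim follows.

**Merging.** *If $O_s$ contains two intersecting lattice rectangles whose merge has dimensions $a\times b$, then $O_{s+(a+b)\beta^4}$ contains the merge.*

If three corners of a unit lattice square are in $O$, their tiles cover the fourth tile except for one site. By healing, (G1) and (G2), the fourth corner joins within time $\beta^4$. Iterate outwards from the cross through a common point of the two rectangles.

**Spreading.** *Let $(x,y)\in O_s$ and $J\times\{y-1\}\subset O_s$, where $J$ is an interval with $x\in J\subset[x-L,x+L]$. Then $J\times\{y\}\subset O_{s+L/c}$.*

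Noise in the tiles involved cuts the time interval into at most $K_0+1$ pieces. In each piece, after time $\beta^3$ for healing, the row advances along any run. By (G3), it has time to advance by $(1-\delta/2)L/c-O(\beta^3)\ge L$ in each direction.

Call a $U_1$-mark at $(z,s)$ *good* if it wins its race and there is no noise within distance $2Q$ of $z$ during $[s-\beta^3,s+\beta^3]$.

**New rows.** *If there is a good mark at $((x,y),s)$ and $[x-Q,x+Q]\times\{y-1\}\subset O_{s-\beta^3}$, then $(x,y)\in O_{s+\beta^3}$.*

The tiles below have healed by time $s$, so the marked site becomes plus. It stays plus until a horizontal neighbour is plus. The pair is then stable, and it spreads across the tile by (G1).

**Proposition 8.** *Fix $n\ge5Q$. Whp the following holds. Suppose that an $n\times n$ box within distance $t_*$ of the origin contains $x$ and is all plus at time $s$. Then, for $s+\delta t_*\le u\le2t_*$, the set $O_u$ contains the square with centre $x$ and radius $(1-3\delta)v(u-s-\delta t_*)$.*

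*Proof.* We describe upward growth. The other directions are identical after labelling tiles by another corner. Condition on noise satisfying (G2).

*Initial growth.* Consider a block of three consecutive sites and $L$ time units. With probability at least $\varepsilon L/2$, its middle site has a good mark whose race is decided in the block. Disjoint blocks are independent. So whp every segment of $r$ sites, $3\le r\le T$, has a good mark in every time interval of length $\beta^2/(r\varepsilon)$.

By the new-row and merging facts, a square of radius $r\in[2Q,T]$ in $O$ grows to radius $r+1$ in time $O(\beta^2/(r\varepsilon)+r\beta^4)$. Our box therefore produces a square of radius $T$ in time $O(\beta^8/\varepsilon)=o(t_*)$.

*Linear growth.* Each cell independently contains a good mark with an internal race with probability at least $(2/3-o(1))\varepsilon L^2$. Since $v^2/2=2\varepsilon/3$, we can couple the marks with the processes $\Pi_y$ of Lemma 3 so that every cell of row $y$ containing a point of $\Pi_y$ contains a good mark.

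Suppose that $[x_0-T,x_0+T]\times\{y\}\subset O_{s_0}$, with $s_0$ an integer. Take $w=\beta^6$ and $\eta=\delta$. Concatenate the chains of Lemma 3(b) between the points $(x_0,s_0+kT)$, $k\ge0$. The resulting points satisfy (3) and $|x_j-x_0|\le T/2$. We claim that, for $|x-x_0|\le T$,
$$(x,y+j)\in O\quad\text{by time }s_j+w/2+|x-x_j|/c.$$
This holds for $j=0$. If it holds for $j$, then by (3), $(x,y+j)\in O$ by time $s_{j+1}-w/2+|x-x_{j+1}|/c$. Since $w\gg L$, the good mark in the cell of $(x_{j+1},s_{j+1})$ starts row $y+j+1$. Repeated spreading reaches $x$ by time $s_{j+1}+|x-x_{j+1}|/c+O(L)$. This proves the claim.

So an arm of $O$ advances by $\lfloor(1-2\delta)M\rfloor$ rows per time $T$, up to an overall delay $O(T)$. The four arms merge into a square in time $O(\beta^4vt_*)=o(t_*)$. ∎

## 6. Droplets grow at speed at most $v$

In this section the dynamics runs in $\Lambda=[-50t_*,50t_*]^2$ with minus boundary conditions. A plus site is *red* if its cluster is large. A *birth* occurs when a cluster becomes large without containing any previously red point. At birth, a cluster has diameter at most $4K+2$ and duration at most $3T_0$. Put $v'=(1+3\delta)v$.

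**Proposition 9.** *Whp the following holds for all integers $0\le u\le t_*$. Let $R_1,\dots,R_m$ be rectangles at mutual distances greater than $2T$. Suppose that their union contains all sites red at time $u$ and all clusters born during $[u,u+T]$. Then every site red during $[u,u+T]$ is within distance $v'T$ of their union.*

*Proof.* We exclude a first violation through the top of a rectangle. The other three sides are symmetric.

*Step 1: short-lived sites.* Put $K_1=2K+3$. A $U_1$-mark is *near* $(z,s)$ if it is within distance $1$ of $z$ and its time is in $[s-L,s]$. The point $(z,s)$ is *defective* if two $U_1$-marks are near it, or if there is a $U_0$-mark within distance $K_1$ of $z$ during $[s-3T_0,s]$. It is *special* if it is defective or has a $U_1$-mark near it.

Every cluster begins at a $U_0$-mark. So if $(z,s)$ is not defective, all plus sites within distance $1$ of $z$ are red just before time $s$.

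A $U_1$-mark is *abortive* if its race is internal and lost, and *effective* otherwise. A site flipped to plus by an abortive mark at a non-defective point is *provisional* until its next $D_1$-mark or until it turns minus. This lasts at most $L$. A red site that is not provisional is *firm*. We have two facts.

- **(F1)** A provisional site had a firm neighbour just before it flipped. Indeed, it had a plus neighbour, and non-defectiveness makes that neighbour red and not provisional. In particular, provisional sites are red.
- **(F2)** If a site becomes red or firm other than through a birth, then some site within distance $K_1$ was firm earlier. Indeed, either it was provisional, or it flipped next to a red site, or its small cluster was joined to a red site by one flip. Now use (F1).

*Step 2: estimates on the marks.* Consider a block of $6T$ columns, $\lceil2M\rceil$ rows and duration $T$. A given row contains a defective point of the block with probability
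$$O\big(T^2L\varepsilon^2+T(T+T_0)e^{-\beta(4-h)}\big)=e^{-\Omega(\beta)}.$$
Rows more than $2K_1$ apart are independent. So, for a constant $K_2$, whp every such block has at most $K_2$ rows containing defective points. The expected number of marks that make points of the block special is $O(T^2M\varepsilon)=O(\beta^6)$. So whp at most $\beta^7$ columns contain special points of the block.

Each cell independently contains an effective mark with probability at most $(2/3+o(1))\varepsilon L^2$. Couple the marks with the processes $\Pi_y$ of Lemma 3, for $c=1+\delta$, so that every such cell in row $y$ contains a point of $\Pi_y$. Assume (G3), and Lemma 3(a) with $w=-\beta^{10}$ and $\eta=\delta/(K_2+1)$.

*Step 3: one backward move.* Suppose that the first violation is through the top of $R_i$, which has height $y_0$. Consider only times from $u$ up to the violation, and sites within distance $T/2$ of $R_i$. By (F2), the red sites among these stay within distance $v'T+K_1$ of $R_i$.

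Let $\theta_y(x)$ be the first such time at which column $x$ has a firm site of height at least $y$. Suppose that $y>y_0+K_1$, and that $z=(x,y')$, with $y'\ge y$, becomes firm at time $s=\theta_y(x)$. We claim that one of the following holds.

- **(a)** $(z,s)$ is special, and $\theta_y(x')<s$ for some $|x'-x|\le K_1$.
- **(b)** There is a $U_2$-mark at $((x,y),s)$, and $\theta_y(x')<s$ for some $x'=x\pm1$.
- **(c)** $\theta_y(x-1)<s$ and $\theta_y(x+1)<s$.
- **(d)** There is an effective mark at $((x,y),s)$, and $\theta_{y-1}(x)<s$.
- **(e)** $(z,s)$ is defective, $y'<y+K_1$, and $\theta_{y-K_1}(x')<s$ for some $|x'-x|\le K_1$.

If $(z,s)$ is not special, then $z$ flips by a $U_2$-mark and has two firm neighbours. Its upper neighbour is not firm, and its lower neighbour can be firm only if $y'=y$. This gives (b) or (c).

Now let $(z,s)$ be special, and suppose that (a) fails. Then no site of height at least $y$ within distance $K_1$ of $z$ was firm earlier. By (F2), $y'<y+K_1$, and (e) holds if $(z,s)$ is defective.

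Otherwise exactly one $U_1$-mark is near $(z,s)$. All plus neighbours of $z$ are red, and only the lower one can be firm. There are three cases.

1. *The site $z$ was provisional and survives a $D_1$-mark.* Then it has two plus neighbours, neither of them provisional. This is impossible.
2. *It flips by a $U_2$-mark.* Then a horizontal or upper neighbour is provisional. A horizontal one would have won its race. An upper one had, by (F1), a firm neighbour of height at least $y$. Both are impossible.
3. *It flips by the $U_1$-mark.* This mark is effective, since $z$ becomes firm. No neighbour is provisional, so the lower neighbour is firm and $y'=y$. This gives (d).

*Step 4: the backward path.* By (F1), $\theta_y(x)$ is finite for some $x$ at the level $y=\lfloor y_0+v'T-1\rfloor$. Starting there, repeatedly move to the pair (column, level) with smaller $\theta$ supplied by (a)–(e). Stop when the level is at most $y_0+K_1$. Apply Step 2 to the block above height $y_0$ centred at the starting column.

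On a fixed level, the visited columns are distinct. So, while the path is in the block, it makes at most $\beta^7$ moves (a) per level. A move (c) cannot follow a move (b) or (c). Consecutive moves (b) form a run, read backwards. By (G3), the horizontal displacement on one level is at most $(1+\delta)$ times the elapsed time, plus $O(\beta^9)$. The total displacement is therefore less than $2T$, and the path never leaves the block.

Different moves (e) use defective points in different rows, so there are at most $K_2$ of them. The number of moves (d) is thus at least $(1+3\delta)M-O(1)$.

Replace the effective mark of each move (d) by a Poisson point in its cell. Cutting at the moves (e) gives at most $K_2+1$ chains with $w=-\beta^{10}$, of total duration at most $T+O(L)$. By Lemma 3(a), they contain at most $(1+2\delta)M+o(1)$ points altogether. This is a contradiction. ∎

Assign to each birth a time $s$ and a site $x$ of its cluster.

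**Corollary 10.** *Whp, for every $t\le t_*$, the red sites at time $t$ lie in the closure of the squares with centre $x$ and radius $v'(t+\delta t_*-s)$, taken over all births $(x,s)$ with $s\le t+T$.*

*Proof.* Let $\mathcal C_k$ be the closure of the squares with centre $x$ and radius $v'(kT-s)+3T$, over births with $s\le(k+1)T$. Shrink each of its rectangles by $T$ on every side, and call the result $\mathcal C_k^-$. These rectangles are more than $2T$ apart and contain the clusters born by time $(k+1)T$.

We show by induction that $\mathcal C_k^-$ contains the red sites at time $kT$. This is trivial for $k=0$. If it holds for $k$, Proposition 9 keeps the red sites within distance $v'T$ of $\mathcal C_k^-$ until time $(k+1)T$. Enlarging all rectangles by $v'T$ commutes with merging, so this neighbourhood lies in $\mathcal C_{k+1}^-$.

In particular, the red sites at any time $t\in[kT,(k+1)T]$ lie in $\mathcal C_k$. Since $T=o(vt_*)$, the claim follows. ∎

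## 7. Proof of Theorem 1

By monotonicity, it suffices to consider the times $(1\pm\gamma)t_*$. Take $\delta$ small in terms of $\gamma$, and then $n$ large.

### The origin is plus at time $(1+\gamma)t_*$

Partition space-time into blocks of size $n\times n\times T_2$. A block *succeeds* if the box dynamics driven by its marks goes from $\boxminus$ to $\boxplus$. In that case the box also becomes all plus in the true process. Blocks are independent. By Lemma 7(a), we can couple them with a Poisson process of intensity $(1-\delta)I$ so that every block containing a point succeeds.

Put $t=(1+\gamma/2)t_*$. To each Poisson point $(x,s)$ with $s\le t$, attach the square with centre $x$ and radius $(1-3\delta)v(t-s)$. By Proposition 8, whp all these squares within distance $t_*/2$ of the origin are contained in $O_{t+2\delta t_*}$.

Measure lengths in the unit $\ell=2(1-3\delta)vt$. The squares then form $\mathcal P_p$, where
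$$p=(1-\delta)It\ell^2\ge(1+\gamma)p_*,\qquad p\asymp1/\beta.$$
Consider the region within $\beta^{-10}/v$ units of the origin. It contains $\varepsilon^{-1}\beta^{-O(1)}$ disjoint integer translates of $[-2N,2N]^2$. By Proposition 6(a) and (2), the closure of the squares in each translate contains an $N\times N$ square with probability at least $\varepsilon^{1/(1+\gamma)+o(1)}$. By independence, whp this happens in some translate.

Whp every translate has at most $\beta^6$ squares, and each merge takes time $O(\beta^7\ell)$. So $O$ contains an integer translate of $[0,N]^2$ after a further time $o(t_*)$.

Next consider all squares $y+[0,N]^2$ in the region, with $y\in(\frac14\mathbb Z)^2$. Except with probability $e^{-9pN/32}=e^{-\Omega(\beta^2)}$, a given side meets a Poisson square that protrudes from it by at least $1/4$. Whp this holds for all these sides.

One merge therefore moves our square by $1/4$ in any chosen coordinate direction. It reaches the origin in time
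$$O(\beta^{-10}v^{-1}\cdot\beta^7\ell)=O(\beta^{-3}t_*).$$
Thus whp $0\in O$ by time $(1+\gamma)t_*-\beta^3$. With probability $1-o(1)$, its tile has no noise in the following $\beta^3$ time units. Healing shows that the origin is plus at time $(1+\gamma)t_*$.

### The origin is minus at time $t=(1-\gamma)t_*$

Marks occur at total rate $2$ per site. So the probability that a sequence of marks carries influence from outside $\Lambda$ to the origin by time $t_*$ is at most $\sum_{m\ge50t_*}(8t_*)^m/m!=o(1)$. We may therefore work in $\Lambda$.

If the origin is plus but not red at time $t$, there is a $U_0$-mark within distance $2K$ during $[t-3T_0,t]$. This has probability $o(1)$. It remains to show that the closure in Corollary 10 is unlikely to contain the origin. Put
$$t'=t+3\delta t_*,\qquad\ell=2v't',\qquad p=(1+3\delta)It'\ell^2\le(1-\gamma)p_*.$$
Again $p\asymp1/\beta$.

*Births are local.* Cover space-time by blocks of size $n\times n\times T_2$, with spatial spacing $n-4K-3$ and time spacing $T_2-3T_0$. A block is *active* if its box dynamics, started from $\boxminus$, has a large cluster.

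Every cluster at birth lies in some block, and that block is active. To see this, note that every plus neighbour of a point of the cluster belongs to the cluster. By induction over the marks, the whole cluster is therefore plus in the box dynamics.

*Comparison with $\mathcal P_p$.* Fix a square window of radius $N\ell$, and take the closure of the squares from births in that window. Let $A$ be either the event that this closure contains the centre of the window, or the event that it has a rectangle with long side at least $p^{-2}\ell$. Let $A'$ be the corresponding event in Proposition 6(c) or (b). We claim that
$$P(A)\le2P(A')+e^{-\beta^2}.\tag{7}$$

The blocks split into eight classes of disjoint, hence independent, blocks. The expected number of active blocks meeting the window before time $t_*$ is $O(\beta^5)$. So there are at most $\beta^6$ of them, except with probability $e^{-\beta^2}$.

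Partition space-time into cuboids of size $(\ell/\beta)\times(\ell/\beta)\times(t_*/\beta)$, with an independent uniform shift. A given block is cut by this partition with exponentially small probability. So, given at most $\beta^6$ active blocks, none is cut with probability at least $1/2$.

For a fixed shift, the cuboids independently contain an entire active block. By Lemma 7(b), each does so with probability at most $(1+2\delta)IV=o(1)$, where $V$ is its volume. Couple them with a Poisson process of intensity $(1+3\delta)I$ that has a point in every such cuboid.

To each Poisson point $(x',s')$ with $-\delta t_*\le s'\le t+2\delta t_*$, attach the square with centre $x'$ and radius $v'(t+2\delta t_*-s')$. In the unit $\ell$, these squares form $\mathcal P_p$. If no active block is cut, each birth square is contained in the square of a Poisson point in the same cuboid. Monotonicity of the closure gives (7).

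*Conclusion.* Suppose that the origin lies in the closure of all the birth squares. If its rectangle has long side less than $p^{-2}\ell$, it is spanned by births in the window centred at the origin. This has probability $o(1)$, by (7) and Proposition 6(c).

Otherwise some spanned rectangle has long side between $p^{-2}\ell$ and $2p^{-2}\ell$. It lies in one of $O((t_*/\ell)^2)=O(1/\varepsilon)$ windows. By (7), Proposition 6(b) and (2), this has probability at most
$$O(1/\varepsilon)\big(\varepsilon^{1/(1-\gamma)-o(1)}+e^{-\beta^2}\big)=o(1).\qquad∎$$

**Remark.** The Kolmogorov–Avrami law for independently growing squares predicts the plus density $1-\exp(-\frac43Iv^2t^3)$. At time $2t_*$ this is $O(1/\beta)$, whereas the true density tends to $1$.

## 8. Proof of Theorem 2

Put $\beta=\log(1/I)$ and $v=\sqrt{2\varepsilon}$, and define $t_*$ by (2). This is the time stated in Theorem 2. The hypotheses make $1/\varepsilon$ and $\varepsilon t_*$ exponentially large in $\beta$.

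Use marks $U_0,U_1,U_2$ of rates $I$, $\varepsilon-I$ and $1-\varepsilon$, with no $D$-marks. Every race is now won. The factor $2/3$ in the cell probabilities becomes $1$, which matches $v^2/2=\varepsilon$. Section 4 is not needed, because the nuclei are exactly the $U_0$-marks. After independent uniform displacements within unit squares, they form a Poisson process of intensity $I$.

For the upper bound on the time, whp every site has a $U_1$-mark in every interval of length $\beta^2/\varepsilon$. So each nucleus produces an infected $5Q\times5Q$ box in time $O(\beta^2/\varepsilon)=o(t_*)$. Section 5 and the first half of Section 7 then apply.

For the lower bound, declare all infected sites red and firm, all $U_1$-marks effective, and no point defective. Let the births be the $U_0$-marks, and take $K=K_2=0$. In Step 3 of Proposition 9, a flip by a $U_2$-mark gives (b) or (c), and a flip by a $U_1$-mark gives (a) or (d). The rest of Section 6 is unchanged. The second half of Section 7 applies, with (7) now immediate from the Poisson law of the nuclei. ∎
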